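\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheoremstyle{titled}{2mm}{2mm}{}{}{\bfseries}{}{ }{\thmnumber{#2}.\thmnote{ #3}}
\theoremstyle{titled}
\newtheorem{fact}[theorem]{}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cle}{\preccurlyeq}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\hh}{HH}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title{Koszul Pairs and the Homology of Free Loop Spaces}
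\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected space whose homology over a field is finite dimensional. Using the Koszul pair formed by the chains on $\Omega X$ and their bar construction, we prove that the homology of $\Omega X$ grows either polynomially or exponentially, and that in the second case the homology of the free loop space has the same upper exponential growth rate. Over the rationals this rate is a limit. This proves Vigu\'e-Poirrier's conjecture on rationally hyperbolic spaces. We also extend the theorem of Vigu\'e-Poirrier and Sullivan to every characteristic: if the cohomology of a simply connected closed manifold over some field is not generated by one element, then the Betti numbers of its free loop space are unbounded. Consequently, every Riemannian metric on such a manifold has infinitely many closed geodesics.
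\end{abstract}

\subjclass[2020]{Primary 55P35; Secondary 16E40, 53C22 and 55P62}
\maketitle

\section*{Introduction}

The free loop space $\LL X$ of a space $X$ consists of all maps from the circle to $X$. Gromoll and Meyer \cite{GM} proved that every Riemannian metric on a simply connected closed manifold $M$ has infinitely many geometrically distinct closed geodesics, provided that the Betti numbers of $\LL M$ over some field are unbounded. Vigu\'e-Poirrier and Sullivan \cite{VS} showed that over $\Q$ this happens exactly when the algebra $\h^\ast(M;\Q)$ is not generated by one element. Two problems arose from these results, and we solve both.

The first one concerns the size of the Betti numbers. Gromov \cite{Gr} used them to count the closed geodesics of a generic metric, and he expected them to grow exponentially for most manifolds. A simply connected space with finite dimensional rational homology is called \emph{rationally hyperbolic} if $\pi_\ast(X)\ot\Q$ is infinite dimensional. In 1984 Vigu\'e-Poirrier \cite{Vi} conjectured that $\h_\ast(\LL X;\Q)$ grows exponentially for every such space. She proved this for wedges of spheres and for manifolds of category two. Lambrechts treated connected sums \cite{La1} and coformal spaces \cite{La2}. F\'elix, Halperin and Thomas \cite{FHT4,FHT5} studied a stronger property, in which the growth is regular and has the same rate as for the based loop space $\Omega X$. They, and later Huang and Theriault \cite{HT}, established it for further classes of spaces. To our knowledge the general case has remained open.

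The second problem is whether the theorem of Vigu\'e-Poirrier and Sullivan holds over $\F_p$. McCleary \cite{Mc} proved its analogue for $\Omega X$. For free loops it is known for homogeneous spaces \cite{MZ}, for primes that are large compared with the dimension \cite{HV}, and for manifolds such that $\h_\ast(\Omega M;\F_p)$ grows polynomially \cite{JM}. If the growth of $\h_\ast(\Omega M;\F_p)$ is not polynomial, then by \cite{FHT2} it is at least of order $K^{\sqrt n}$ for some $K>1$. Whether it must be exponential, as it is over $\Q$, was left open there.

Our setting resembles the Koszul pairs of Jara, L\'opez Pe\~na and \c Stefan \cite{JLS}. They study a graded ring $A$ together with a coring $C$ and a map $\theta$ from $C$ to $A$ that makes $A\ot C$ an acyclic complex. Then $C$ is the Tor coring of $A$, the two-sided complex $A\ot C\ot A$ resolves $A$, and a second differential on $A\ot C$ computes Hochschild homology. A similar scheme applies to the algebra $A$ of chains on $\Omega X$. Here the Tor coring is $\h_\ast(X)$, which is finite dimensional, and the Hochschild homology is $\h_\ast(\LL X)$. Since $A$ has a differential, we use the chain version of a Koszul pair, which goes back to Brown \cite{Br}, and not the theorems of \cite{JLS} themselves. It is described in the first section. As in the last part of \cite{JLS}, the additional structure that we exploit is that $A$ is a bialgebra.

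In order to state the results we need some notation. Let $X$ be a simply connected space whose reduced homology over a field $\Bbbk$ is nonzero and finite dimensional, with top degree $d$. We set
\[
 u_n:=\dim\h_n(\Omega X;\Bbbk)\qquad\text{and}\qquad b_n:=\dim\h_n(\LL X;\Bbbk),
\]
and we denote by $\rho$ the radius of convergence of $\sum u_nt^n$. In the second section we show that there are positive constants $c$ and $c'$ such that
\[
 c\,\rho^{-n}\leq\max\{u_n,\dots,u_{n+d-2}\}\leq c'\,n^{d-1}\rho^{-n}
\]
for all $n\geq1$. Thus loop space homology grows either polynomially or exponentially in every characteristic, see Corollary \ref{co:dichotomy}.

The third section deals with free loops. By Theorem \ref{te:free}, if $\rho<1$ then, over any field,
\[
 \sum_{n\geq0}b_n\rho^n=\infty\qquad\text{and}\qquad\limsup_{n\to\infty}\,b_n^{1/n}=\rho^{-1}.
\]
The proof is short. The Koszul pair allows us to rebuild $\h_\ast(\Omega X)$ from $\h_\ast(\Omega X)\ot\h_\ast(\LL X)$. The part that comes from $\h_{<j}(\LL X)$ is annihilated by $j$-fold cup products. But, in an asymptotic sense, these products span almost all of $\h^\ast(\Omega X)$. Hence no tail of the series $\sum b_n\rho^n$ can be small.

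In the fourth section we take $\Bbbk=\Q$ and we show that large Betti numbers occur near every large degree. In particular, by Theorem \ref{te:rational}, every rationally hyperbolic space satisfies
\[
 \lim_{n\to\infty}(b_0+\dots+b_n)^{1/n}=\rho^{-1}>1.
\]
This is Vigu\'e-Poirrier's conjecture, with the best possible rate.

Geometric applications are collected in the last section. Theorem \ref{te:unbounded} answers the second problem for all simply connected closed manifolds. In its proof the case of polynomial growth is quoted from Jones and McCleary \cite{JM}, and our results cover all the other cases. It follows, for instance, that every simply connected closed Riemannian manifold with torsion in its homology has infinitely many closed geodesics, see Corollary \ref{co:geodesics}.

\section{Koszul pairs of chain algebras}

In this section we fix the terminology and we derive some inequalities from the complexes of a Koszul pair. Throughout, $\Bbbk$ is a field and $\ot=\ot_\Bbbk$. Complexes are concentrated in nonnegative degrees, their differentials have degree $-1$, and $\Sigma$ denotes the suspension.

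\begin{fact}[Series.]
The \emph{series} of a graded vector space $V$ of finite type is $\sum_i\dim V_i\,t^i$. For power series $f$ and $g$ we write $f\cle g$ if each coefficient of $f$ is at most the corresponding coefficient of $g$. The sum of the terms of $f$ of degree at most $n$ is denoted by $f^{\leq n}$. The series $f^{<n}$, $f^{>n}$ and $f^{\geq n}$ are defined likewise.
\end{fact}

\begin{fact}[The Koszul pair of a chain algebra.]
Let $A$ be an augmented chain algebra with $A_0=\Bbbk$, and let $\overline A$ be its augmentation ideal. By a \emph{module} we mean a differential graded left $A$-module. Let $C:=\bigoplus_{p\geq0}(\Sigma\overline A)^{\ot p}$ be the normalized bar construction. It is a chain coalgebra with $C_0=\Bbbk$ and $C_1=0$. The projection onto $\Sigma\overline A$ defines a twisting morphism $\theta:C\to A$. For a module $W$ we have the twisted tensor products
\[
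 \K(W):=C\ot_\theta W\qquad\text{and}\qquad A\ot_\theta C\ot_\theta W,
\]
that is, the one-sided and the two-sided bar complexes, see \cite[\S19]{FHT3} and \cite[Chapter 2]{LV}. The pair $(A,C)$ is \emph{Koszul}, in the sense that $\K(A)\to\Bbbk$ and $A\ot_\theta C\ot_\theta W\to W$ are quasi-isomorphisms. We set
\[
 T(W):=\h(\K(W))=\tor^A(\Bbbk,W).
\]
The functor $T$ inverts quasi-isomorphisms and takes short exact sequences to long exact sequences.
\end{fact}

\begin{fact}[Two spectral sequences.]
The terms of the differentials that involve $\theta$ lower the degree in $C$ by at least $2$. Hence the filtration of $\K(W)$ by the subcomplexes $C_{\leq s}\ot W$ gives a first quadrant spectral sequence
\begin{equation}\label{ss1}
 E^2_{s,q}=\h_s(C)\ot\h_q(W)\Longrightarrow T_{s+q}(W).
\end{equation}
For the same reason, the filtration of $A\ot_\theta C\ot_\theta W$ by the subcomplexes $A\ot\K(W)_{\leq s}$ gives a first quadrant spectral sequence
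\begin{equation}\label{ss2}
 E^2_{s,q}=\h_q(A)\ot T_s(W)\Longrightarrow \h_{s+q}(W).
\end{equation}
Both are natural in $W$.
\end{fact}

\begin{fact}[Notation and assumptions.]\label{fa:assumptions}
We assume that $\h(A)$ has finite type, and that $\h(C)$ is finite dimensional and different from $\Bbbk$. Their series are denoted by
\[
 P(t)=\sum_{n\geq0}u_nt^n\qquad\text{and}\qquad Q(t),
\]
respectively. Let $\rho$ be the radius of convergence of $P$. Let $d$ be the degree of $Q$, and let $\ell$ be the number of its nonzero coefficients. Since $C_1=0$, we have $2\leq\ell\leq d$.

All our modules have homology of finite type. We write $h_W$ for the series of $\h(W)$ and $\tau_W$ for the series of $T(W)$.
\end{fact}

\begin{lemma}\label{le:basic}
Let $W$ be a module.
\begin{enumerate}
\item We have $\tau_W\cle Q\,h_W$ and $h_W\cle\tau_W P$.
\item If $\h_i(W)=0$ for $i>n$, then $T_i(W)=0$ for $i>n+d$, and $T_{n+d}(W)\cong\h_d(C)\ot\h_n(W)$.
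\end{enumerate}
\end{lemma}

\begin{proof}
The inequalities follow from \eqref{ss1} and \eqref{ss2}. Under the hypothesis of (2), the second page of \eqref{ss1} lies in the rectangle $s\leq d$, $q\leq n$. No differential enters or leaves its corner $(d,n)$.
\end{proof}

The second inequality in (1) has a version for morphisms, which will be our main tool.

\begin{proposition}\label{pr:rank}
Let $f:W\to W'$ be a morphism of modules, and let $r_f$ be the series of the image of $\h(f)$. Then, for every integer $n$,
\[
 r_f\cle\bigl(\tau_{W'}^{\leq n}+\tau_W^{>n}\bigr)P.
\]
\end{proposition}

\begin{proof}
Let $F$ denote the filtration on the abutment of \eqref{ss2}. The map $\h(f)$ sends $F_n\h(W)$ to $F_n\h(W')$. Hence its rank in degree $i$ is at most
\[
 \dim F_n\h_i(W')+\dim\bigl(\h_i(W)/F_n\h_i(W)\bigr).
\]
The first term is bounded by the columns $s\leq n$ of \eqref{ss2} for $W'$. The second one is bounded by the columns $s>n$ of \eqref{ss2} for $W$.
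\end{proof}

We also need the following form of the well-known ghost lemma.

\begin{lemma}\label{le:ghost}
If $f$ is a composite of $\ell$ morphisms of modules, each of which vanishes in homology, then $T(f)=0$.
\end{lemma}

\begin{proof}
Let now $F$ denote the filtration on the abutment of \eqref{ss1}. A morphism that vanishes in homology vanishes on $E^2$, hence on $E^\infty$. So it maps $F_s$ to $F_{s-1}$. We have $F_{-1}=0$, the space $F_d$ is the whole abutment, and $F_s=F_{s-1}$ unless $s$ is one of the $\ell$ degrees with $\h_s(C)\neq0$. The claim follows.
\end{proof}

\begin{fact}[Truncations and tensor products.]
For a module $W$, let $W_{\geq n}$ consist of the cycles of degree $n$ and of all the components of higher degree. This is a submodule, because $A_0=\Bbbk$. Its homology is $\h_{\geq n}(W)$, and the homology of $W/W_{\geq n}$ is $\h_{<n}(W)$.

We say that $A$ is a \emph{chain bialgebra} if it is equipped with a morphism of chain algebras $A\to A\ot A$ which is coassociative and has the augmentation as a counit. Then a tensor product of modules is a module with respect to the diagonal action. We do not require cocommutativity.
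\end{fact}

\begin{lemma}\label{le:tensor}
Let $A$ be a chain bialgebra, and let $W$ and $Z$ be modules.
\begin{enumerate}
\item We have $\tau_{W\ot A\ot Z}=h_W\,h_Z$.
\item If $\h(Z)$ is finite dimensional, then $\tau_{W\ot Z}\cle\tau_W\,h_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the complex underlying $W\ot Z$, and let $A$ act on the first factor of $A\ot V$ only. The formula
\[
 a\ot w\ot z\longmapsto a\cdot(w\ot1\ot z)
\]
defines a morphism of modules $A\ot V\to W\ot A\ot Z$. In homology it sends $a\ot w\ot z$ to $\pm w\ot a\ot z$ plus terms whose middle factor has smaller degree than $a$. Thus it is a quasi-isomorphism. Since $\K(A\ot V)=\K(A)\ot V$ is quasi-isomorphic to $V$, we get (1).

For (2) we filter $Z$ by the submodules $Z_{\geq n}$, which are acyclic for large $n$. The quotient $Z_{\geq n}/Z_{\geq n+1}$ maps by a quasi-isomorphism of modules onto $\h_n(Z)$, placed in degree $n$ and endowed with the trivial action. Moreover, $W\ot\h_n(Z)$ is a direct sum of $\dim\h_n(Z)$ copies of $\Sigma^nW$. We conclude by the long exact sequences for $T$.
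\end{proof}

\section{The growth of loop space homology}

We keep the assumptions of \S\ref{fa:assumptions}. In this section we determine $u_n$ up to a polynomial factor and a bounded shift of the degree. We begin with the lower bound. It shows in particular that $P$ diverges at $\rho$, a property that Anick \cite{An} proved for the Hilbert series of finitely generated graded algebras.

\begin{proposition}\label{pr:lower}
We have $0<\rho\leq1$ and, for every $n\geq1$,
\[
 \sum_{i=n}^{n+d-2}u_i\rho^i\geq\frac1{Q(\rho)}.
\]
In particular, $P(t)$ tends to infinity as $t$ increases to $\rho$.
\end{proposition}

\begin{proof}
Since $T(A)=\Bbbk$, Lemma \ref{le:basic}(2) shows that $P$ is not a polynomial. Its coefficients are integers, so $\rho\leq1$.

Let $J:=A_{\geq n}$. For $i\geq1$ we have $T_i(J)\cong T_{i+1}(A/J)$, and this space vanishes for $i>n+d-2$ by Lemma \ref{le:basic}(2). Together with Lemma \ref{le:basic}(1), this gives
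\[
 \tau_J\cle Q\cdot\sum_{i=n}^{n+d-2}u_it^i\qquad\text{and}\qquad P=P^{<n}+h_J\cle P^{<n}+\tau_JP.
\]
Thus $\tau_J$ is a polynomial without constant term. Iterating the second inequality, we get $P\cle P^{<n}\sum_{k\geq0}\tau_J^k$. Therefore $P$ converges at every $t>0$ with $\tau_J(t)<1$. It follows that $\rho>0$ and, by continuity, that $\tau_J(\rho)\geq1$. The first inequality now yields the claim.
\end{proof}

The upper bound uses the comultiplication. The next proof is a quantitative form of an argument of Gerko \cite{Ge}, who bounded the number of strongly Tor-independent modules over an artinian ring by its Loewy length. Comparisons between the Betti numbers of a complex and the size of its homology are also used, over local rings, in \cite{Bass}.

\begin{proposition}\label{pr:spread}
If $A$ is a chain bialgebra, then for all $n\geq0$ and $0<t<\rho$ we have
\[
 (u_nt^n)^\ell\,t^d\leq\ell\,P(t)^{\ell-1}.
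\]
\end{proposition}

\begin{proof}
Let $J:=A_{\geq n+1}$, and let $E$ be the mapping cone of the inclusion $J\to A$. There is an exact sequence of modules
\[
 0\longrightarrow A\longrightarrow E\overset{g}{\longrightarrow}\Sigma J\longrightarrow0.
\]
We have $h_E=P^{\leq n}$. The map $\h(A)\to\h(E)$ is onto, so $\h(g)=0$. For $0\leq i\leq\ell$ we set $W_i:=(\Sigma J)^{\ot i}\ot E^{\ot(\ell-i)}$. If $i<\ell$, then applying $g$ to the first copy of $E$ defines a surjective morphism $f_i:W_i\to W_{i+1}$, with kernel
\[
 N_i:=(\Sigma J)^{\ot i}\ot A\ot E^{\ot(\ell-i-1)}.
\]
Each $f_i$ vanishes in homology, by the K\"unneth formula. Hence $T(f_{\ell-1}\circ\dots\circ f_0)=0$ by Lemma \ref{le:ghost}. In every degree $q$ we deduce that
\[
 \dim T_q(W_0)\leq\sum_{i=0}^{\ell-1}\dim\Ker T_q(f_i)\leq\sum_{i=0}^{\ell-1}\dim T_q(N_i).
\]
By Lemma \ref{le:tensor}(1), and since $t<1$,
\[
 \tau_{N_i}(t)=\bigl(tP^{>n}(t)\bigr)^i\,P^{\leq n}(t)^{\ell-i-1}\leq P(t)^{\ell-1}.
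\]
Thus $\tau_{W_0}(t)\leq\ell P(t)^{\ell-1}$. On the other hand, $T_{\ell n+d}(W_0)\cong\h_d(C)\ot\h_n(A)^{\ot\ell}$ by Lemma \ref{le:basic}(2), so $\tau_{W_0}(t)\geq u_n^\ell\,t^{\ell n+d}$.
\end{proof}

\begin{theorem}\label{te:upper}
If $A$ is a chain bialgebra, then there are constants $c_1$ and $c_2$ such that
\[
 P(t)\leq c_1(\rho-t)^{-\ell}\qquad\text{and}\qquad u_n\leq c_2\,n^{\ell-1}\rho^{-n},
\]
for all $\rho/2\leq t<\rho$ and all $n\geq1$.
\end{theorem}

\begin{proof}
Let $\kappa:=\bigl(\ell(2/\rho)^d\bigr)^{1/\ell}$. By Proposition \ref{pr:spread}, for $\rho/2\leq t<\rho$ and $n\geq 0$ we have
\begin{equation}\label{ec:spread}
 u_nt^n\leq\kappa\,P(t)^{1-1/\ell}.
\end{equation}
We fix $r$ with $\rho/2<r<\rho$, and we denote by $\mu$ the maximum of $(r-s)^\ell P(s)$ on the interval $[\rho/2,r]$. For $\rho/2\leq s<r$ let $t:=(s+r)/2$. Then $P(t)\leq\mu\,2^\ell(r-s)^{-\ell}$ and $t/(t-s)\leq2/(r-s)$. Hence
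\[
 P(s)=\sum_{n\geq0}u_nt^n\Bigl(\frac st\Bigr)^n\leq\kappa\,P(t)^{1-1/\ell}\,\frac{t}{t-s}\leq\kappa\,2^\ell\mu^{1-1/\ell}(r-s)^{-\ell}.
\]
It follows that $\mu\leq\kappa\,2^\ell\mu^{1-1/\ell}$, that is $\mu\leq(\kappa\,2^\ell)^\ell$. This bound does not depend on $r$. Letting $r$ tend to $\rho$, we obtain the first inequality. The second one follows from the first and from \eqref{ec:spread}, applied with $t=\rho n/(n+1)$, since $(1+1/n)^n<3$.
\end{proof}

\begin{fact}[The Koszul pair of a space.]\label{fa:space}
From now on $X$ is a simply connected space whose reduced homology over $\Bbbk$ is nonzero and finite dimensional. Then $\h_\ast(\Omega X;\Bbbk)$ has finite type. We represent $X$ by a $1$-reduced simplicial set, and we denote its Kan loop group by $G$. This simplicial group is a model for $\Omega X$, and it has only one vertex.

Let $N(-)$ denote the normalized chains with coefficients in $\Bbbk$, endowed with the Alexander--Whitney comultiplication. The shuffle map $N(Y)\ot N(Y')\to N(Y\times Y')$ is a morphism of coalgebras \cite{EM}. Consequently $A:=N(G)$ is a chain bialgebra with $A_0=\Bbbk$. Moreover, for every simplicial set $Y$ with an action of $G$, the complex $N(Y)$ is a module and its comultiplication is a morphism of modules. By Moore's theorem, see \cite{EM}, the functor $T$ computes the homology of the Borel construction:
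\begin{equation}\label{ec:Moore}
 T(N(Y))\cong\h_\ast(EG\times_GY;\Bbbk).
\end{equation}
Taking $Y$ to be a point we get $\h(C)\cong\h_\ast(X;\Bbbk)$. So the assumptions of \S\ref{fa:assumptions} hold, $Q$ is the Poincar\'e polynomial of $X$, and $u_n=\dim\h_n(\Omega X;\Bbbk)$.
\end{fact}

\begin{corollary}\label{co:dichotomy}
There are positive constants $c$ and $c'$ such that, for all $n\geq1$,
\[
 c\,\rho^{-n}\leq\max_{n\leq i\leq n+d-2}\dim\h_i(\Omega X;\Bbbk)\leq c'\,n^{\ell-1}\rho^{-n}.
\]
In particular, $\h_\ast(\Omega X;\Bbbk)$ grows polynomially if $\rho=1$, and exponentially if $\rho<1$.
\end{corollary}

\begin{proof}
We apply Proposition \ref{pr:lower} and Theorem \ref{te:upper} to $A=N(G)$.
\end{proof}

\section{The homology of free loop spaces}

We keep the setting of \S\ref{fa:space}. Our aim is to estimate the series
\[
 B(t):=\sum_{n\geq0}b_nt^n,\qquad\text{where}\quad b_n:=\dim\h_n(\LL X;\Bbbk).
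\]
Betti numbers depend only on the characteristic, so we assume that $\Bbbk$ is a prime field.

\begin{fact}[The adjoint module.]
Let $G^{\ad}$ denote $G$ with the action by conjugation, and let $A^{\ad}:=N(G^{\ad})$. It is classical that $EG\times_GG^{\ad}$ is a model for $\LL X$, and that its homology is the Hochschild homology of $A$, see \cite{BF,Go} and \cite[Chapter 7]{Lo}. By \eqref{ec:Moore},
\begin{equation}\label{ec:adjoint}
 \tau_{A^{\ad}}=B\qquad\text{and}\qquad h_{A^{\ad}}=P.
\end{equation}
Let $I$ be the augmentation ideal of the cohomology algebra $\h^\ast(\Omega X;\Bbbk)$. For $j\geq1$ we denote the series of the ideal $I^j$ by $P_j$.
\end{fact}

\begin{proposition}\label{pr:cup}
For every $j\geq1$ we have $P_j\cle B^{\geq j}P$.
\end{proposition}

\begin{proof}
The identity of $G$ is fixed by conjugation, so it spans a submodule $\Bbbk$ of $A^{\ad}$. The iterated comultiplication, followed by the projection, is a morphism of modules
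\[
 f:A^{\ad}\longrightarrow W':=(A^{\ad}/\Bbbk)^{\ot j}.
\]
The transpose of $\h(f)$ is the cup product $I^{\ot j}\to\h^\ast(\Omega X;\Bbbk)$. Hence $r_f=P_j$. The module $W'$ vanishes in degrees less than $j$, so $\tau_{W'}^{\leq j-1}=0$. We conclude by Proposition \ref{pr:rank}, applied with $n=j-1$.
\end{proof}

\begin{lemma}\label{le:density}
Suppose that $\rho<1$, and fix $j\geq1$. Then $P_j(t)/P(t)$ tends to $1$ as $t$ increases to $\rho$.
\end{lemma}

\begin{proof}
Let $q(t)=\sum q_it^i$ be the series of $I/I^2$. The algebra $\h^\ast(\Omega X;\Bbbk)$ is a connected graded commutative Hopf algebra of finite type over a perfect field. By Borel's theorem \cite[Theorem 7.11]{MM}, it is a tensor product of algebras with one generator. Exactly $q_i$ of these generators have degree $i$. Therefore
\[
 \prod_{i\geq1}(1+t^i)^{q_i}\cle P\cle\prod_{i\geq1}(1-t^i)^{-q_i}.
\]
For $0\leq y\leq\rho$ we have $1+y\geq2^y$ and $-\log(1-y)\leq y/(1-\rho)$. Thus, for $0<t<\rho$,
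\[
 2^{q(t)}\leq P(t)\leq\exp\bigl(q(t)/(1-\rho)\bigr).
\]
By Proposition \ref{pr:lower} it follows that $q(t)$ tends to infinity as $t$ increases to $\rho$. The quotient of the cohomology algebra by $I^j$ is spanned by the products of fewer than $j$ generators. Hence
\[
 0\leq1-\frac{P_j(t)}{P(t)}\leq\frac{(1+q(t))^{j}}{2^{q(t)}},
\]
and the right-hand side tends to zero.
\end{proof}

\begin{theorem}\label{te:free}
Let $\Bbbk$ be any field, and let $X$ be a simply connected space such that $\h_\ast(X;\Bbbk)$ is finite dimensional. If the sequence $\dim\h_n(\Omega X;\Bbbk)$ is not bounded by a polynomial, then $0<\rho<1$ and
\[
 \sum_{n\geq0}b_n\rho^n=\infty,\qquad\limsup_{n\to\infty}\,b_n^{1/n}=\rho^{-1}.
\]
\end{theorem}

\begin{proof}
We have $0<\rho<1$ by Proposition \ref{pr:lower} and Corollary \ref{co:dichotomy}. By Proposition \ref{pr:cup}, for $0<t<\rho$ and $j\geq1$,
\[
 \sum_{n\geq j}b_n\rho^n\geq B^{\geq j}(t)\geq\frac{P_j(t)}{P(t)}.
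\]
In view of Lemma \ref{le:density}, every tail of $\sum b_n\rho^n$ is at least $1$. So this series diverges. On the other hand, $B\cle QP$ by Lemma \ref{le:basic}(1) and \eqref{ec:adjoint}. Thus the radius of convergence of $B$ is exactly $\rho$.
\end{proof}

\begin{remark}
The theorem implies that $b_n>\rho^{-n}/(n\log^2n)$ for infinitely many $n$. This is optimal up to the logarithmic factor. Indeed, for $X=S^3\vee S^3$ and $\Bbbk=\Q$ we have $P=1/(1-2t^2)$, and $\h_\ast(\LL X;\Q)$ is the Hochschild homology of the tensor algebra on two generators of degree $2$. For $n\geq 1$, both $b_{2n}$ and $b_{2n+1}$ count the cyclic words of length $n$ in two letters. Hence $b_n=O(\rho^{-n}/n)$.
\end{remark}

\section{Rationally hyperbolic spaces}

Theorem \ref{te:free} does not exclude long gaps between the degrees in which $b_n$ is large. We now exclude them in characteristic zero. In this section $\Bbbk=\Q$ and $X$ is rationally hyperbolic, so that $\rho<1$ by \cite[\S33]{FHT3}. We shall apply Proposition \ref{pr:rank} to a module $W'$ whose homology, counted with the weight $\rho^i$ in degree $i$, is concentrated near a prescribed degree.

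\begin{fact}[The Lie model.]
Let $\g$ be a Quillen model of $X$. It is a chain Lie algebra in positive degrees, whose homology is $\pi:=\pi_\ast(\Omega X)\ot\Q$. Its enveloping algebra is quasi-isomorphic to the algebra of chains on $\Omega X$, see \cite[\S24 and \S26]{FHT3}. In this section we take $A:=U\g$. This is a cocommutative chain bialgebra with the same series $P$ and $Q$ as before. The graded symmetric powers $\Sym^a$ of a module are modules, and the functors $\Sym^a$ commute with homology.

We have $\h_\ast(\LL X;\Q)\cong\hh_\ast(U\g)$ by \cite{BF,Go}. The latter space is the value of $T$ on the adjoint representation $U\g$, which is isomorphic to $\bigoplus_{a\geq0}\Sym^a\g$ by the Poincar\'e--Birkhoff--Witt theorem, cf. \cite[\S3.3]{Lo}. Therefore
\begin{equation}\label{ec:Hodge}
 B=\sum_{a\geq0}\tau_{\Sym^a\g}.
\end{equation}
Moreover, $P$ is the series of $\Sym\pi$. We denote the series of $\pi$ by $R$, and we set $\lambda(n):=R^{\leq n}(\rho)$.
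\end{fact}

\begin{lemma}\label{le:transfer}
For all positive integers $m$ and $j$ we have
\[
 \tau_{\Sym^j(\g_{\geq m})}\cle B\cdot\bigl(1+t^{-1}R^{<m}\bigr)^j.
\]
\end{lemma}

\begin{proof}
Let $Z:=\Sigma^{-1}(\g/\g_{\geq m})$, so that $h_Z=t^{-1}R^{<m}$. The homotopy fibre $F$ of the projection $\g\to\g/\g_{\geq m}$ is quasi-isomorphic to $\g_{\geq m}$, and it fits into an exact sequence of modules $0\to Z\to F\to\g\to0$. Thus $\Sym^jF$ has a finite filtration with quotients $\Sym^a\g\ot\Sym^{j-a}Z$, where $0\leq a\leq j$. By Lemma \ref{le:tensor}(2),
\[
 \tau_{\Sym^jF}\cle\sum_{a=0}^j\tau_{\Sym^a\g}\,h_Z^{\,j-a}.
\]
We conclude by \eqref{ec:Hodge}, since $h_Z^{\,j-a}\cle(1+h_Z)^j$.
\end{proof}

\begin{lemma}\label{le:log}
There are constants $0<\alpha\leq\beta$ such that $\alpha\log n\leq\lambda(n)\leq\beta\log n$ for all large $n$.
\end{lemma}

\begin{proof}
The part of $\Sym\pi$ of degree at most $n$ involves only generators of degree at most $n$. The elementary estimates used for Lemma \ref{le:density} therefore give
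\[
 P^{\leq n}(\rho)\leq\exp\bigl(\lambda(n)/(1-\rho)\bigr)\qquad\text{and}\qquad2^{R(t)}\leq P(t),
\]
for $0<t<\rho$. By Proposition \ref{pr:lower} we have $P^{\leq n}(\rho)\geq\lfloor n/(d-1)\rfloor/Q(\rho)$, which proves the lower bound. Let now $n\geq2$ and $t:=\rho(1-1/n)$. Then $\rho^i\leq4t^i$ for $i\leq n$, so $\lambda(n)\leq4R(t)\leq4\log_2P(t)$. The upper bound follows from Theorem \ref{te:upper}.
\end{proof}

\begin{fact}[The choice of parameters.]\label{fa:parameters}
We fix an integer $\nu\geq3$ such that $\alpha\nu\geq2\beta+1$. For a large integer $N$ we set
\[
 m:=\lfloor N^{1/(4\nu)}\rfloor,\qquad w:=N^{4/5},\qquad V:=\bigoplus_{m\leq i\leq m^\nu}\pi_i.
\]
Let $\mathcal V$ be a homogeneous basis of $V$, and let $\sigma:=\sum_{v\in\mathcal V}\rho^{|v|}$. By Lemma \ref{le:log} we have $\sigma\leq\beta\nu\log m$, and the elements of degree greater than $m^2$ contribute
\[
 \lambda(m^\nu)-\lambda(m^2)\geq\log m
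\]
to $\sigma$. In particular, $\sigma\geq1$. We give $v\in\mathcal V$ the probability $\rho^{|v|}/\sigma$. The mean value $\mu$ of the degree then satisfies $m^2/(\beta\nu)\leq\mu\leq N^{1/4}$. Finally, let
\[
 j:=\lfloor N/\mu\rfloor\qquad\text{and}\qquad\gamma:=\sigma^j/j!\,.
\]
Note that
\begin{equation}\label{ec:j}
 1\leq j\leq\beta\nu N/m^2\leq N,\qquad|j\mu-N|\leq N^{1/4},\qquad\gamma\geq N^{-j}.
\end{equation}
\end{fact}

\begin{lemma}\label{le:concentration}
Let $S=\sum s_it^i$ be the series of $\Sym^jV$. There is a function $\eta=\eta(N)$, which tends to zero faster than any power of $1/N$, such that
\[
 \sum_{|i-N|\leq w}s_i\rho^i\geq(1-\eta)\gamma\qquad\text{and}\qquad\sum_{|i-N|>w}s_i\rho^i\leq\eta\gamma.
\]
\end{lemma}

\begin{proof}
Let $x:=\rho^m$. We choose $v_1,\dots,v_j\in\mathcal V$ independently at random. Each element of $\mathcal V$ has probability at most $x$, so a repetition occurs with probability at most $j^2x$. All the degrees lie in $[0,N^{1/4}]$. By Hoeffding's inequality \cite[Theorem 2]{Ho}, their sum differs from $j\mu$ by at least $w/2$ with probability at most
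\[
 2\exp\Bigl(-\frac{w^2}{2jN^{1/2}}\Bigr)\leq2\exp\bigl(-N^{1/10}/2\bigr).
\]
Let $\varepsilon:=j^2x+2\exp(-N^{1/10}/2)$. With probability at least $1-\varepsilon$, the elements $v_1,\dots,v_j$ are distinct and their total degree $i$ satisfies $|i-N|\leq w$. The products of $j$ distinct elements of $\mathcal V$ are linearly independent in $\Sym^jV$, and such a product of degree $i$ is obtained with probability $\rho^i/\gamma$. Hence
\begin{equation}\label{ec:window}
 \sum_{|i-N|\leq w}s_i\rho^i\geq(1-\varepsilon)\gamma.
\end{equation}

On the other hand, $S(\rho)$ is at most the coefficient of $z^j$ in
\[
 \prod_{v\in\mathcal V}(1-\rho^{|v|}z)^{-1}=\exp\Bigl(\sum_{k\geq1}\frac{z^k}{k}\sum_{v\in\mathcal V}\rho^{k|v|}\Bigr)\cle\exp\Bigl(\sum_{k\geq1}\frac{z^k}{k}\,\sigma x^{k-1}\Bigr)=(1-xz)^{-\sigma/x}.
\]
Since $\sigma\geq1$, we get
\[
 S(\rho)\leq\frac{\sigma(\sigma+x)\cdots(\sigma+(j-1)x)}{j!}\leq\gamma\exp(j^2x).
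\]
In view of \eqref{ec:window}, we may take $\eta:=\varepsilon+\exp(j^2x)-1$. This function has the required decay, because $j^2x\leq N^2\rho^m$.
\end{proof}

\begin{theorem}\label{te:rational}
Let $X$ be a rationally hyperbolic space, and let $b_n=\dim\h_n(\LL X;\Q)$. There is $\delta>0$ such that, for every large $N$, some degree $i$ satisfies
\[
 |i-N|\leq N^{1-\delta}\qquad\text{and}\qquad b_i\geq\rho^{-i}\exp(-N^{1-\delta}).
\]
In particular, $\lim_{n\to\infty}(b_0+\dots+b_n)^{1/n}=\rho^{-1}>1$.
\end{theorem}

\begin{proof}
We use the notation of \S\ref{fa:parameters}. The projection
\[
 f:W:=\Sym^j(\g_{\geq m})\longrightarrow W':=\Sym^j\bigl(\g_{\geq m}/\g_{\geq m^\nu+1}\bigr)
\]
is surjective in homology, and $\h(W')=\Sym^jV$. Hence $r_f=h_{W'}=S$. Let $n$ be the largest integer less than $N-w$, and let
\[
 y:=\sum_{|i-N|\leq w}\dim T_i(W)\,\rho^i.
\]
We take the terms of degree at most $N+w$ in Proposition \ref{pr:rank}, and we evaluate them at $\rho$. By Lemma \ref{le:concentration} we obtain
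\[
 (1-\eta)\gamma\leq\bigl(\tau_{W'}^{\leq n}(\rho)+y\bigr)P^{\leq2N}(\rho).
\]
Lemma \ref{le:basic}(1) and Lemma \ref{le:concentration} give $\tau_{W'}^{\leq n}(\rho)\leq Q(\rho)\eta\gamma$. By Theorem \ref{te:upper}, there is a constant $c$ such that $P^{\leq2N}(\rho)\leq cN^\ell$. Since $\eta N^\ell$ tends to zero, for large $N$ we have
\begin{equation}\label{ec:y}
 y\geq\frac{\gamma}{2cN^\ell}\geq\frac1{2cN^{\ell+j}}.
\end{equation}

The polynomial $(1+t^{-1}R^{<m})^j$ has degree at most $jm$. By Lemma \ref{le:log}, its value at $\rho$ is at most $N^j$ for large $N$. Thus Lemma \ref{le:transfer} and \eqref{ec:y} imply
\[
 \sum_{N-w-jm\leq i\leq N+w}b_i\rho^i\geq\frac{y}{N^j}\geq\frac1{2cN^{\ell+2j}}.
\]
The sum has at most $2N$ terms, so one of them is at least $1/(4cN^{\ell+2j+1})$. Let $\delta:=1/(5\nu)$. By \eqref{ec:j} and the definitions of $m$ and $w$, both $w+jm$ and $\log(4cN^{\ell+2j+1})$ are less than $N^{1-\delta}$ for large $N$. This proves the first assertion.

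For a large integer $k$, we apply it with $N:=k-\lceil k^{1-\delta}\rceil$. The resulting degree $i$ satisfies $k-o(k)\leq i\leq k$, so the lower limit of $(b_0+\dots+b_k)^{1/k}$ is at least $\rho^{-1}$. The upper limit is at most $\rho^{-1}$, by Theorem \ref{te:free}.
\end{proof}

\begin{remark}
The proof depends on the decomposition \eqref{ec:Hodge}. In positive characteristic we have proved only the statement about the upper limit, and we do not know whether the limit exists.
\end{remark}

\section{Closed geodesics}

In this section $M$ is a simply connected closed smooth manifold of positive dimension. We combine the preceding results with some known theorems, which we first recall.

\begin{fact}[Known results.]\label{fa:known}
Closed geodesics are called \emph{geometrically distinct} if their images are distinct. A metric is \emph{bumpy} if all its closed geodesics are nondegenerate. This is a generic condition. We shall use the following theorems.
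\begin{enumerate}
\item If $\h^\ast(M;\Q)$ is not generated by one element as an algebra, then the rational Betti numbers of $\LL M$ are unbounded \cite{VS}.
\item If $\h^\ast(M;\F_p)$ is not generated by one element and $\h_\ast(\Omega M;\F_p)$ grows polynomially, then the Betti numbers of $\LL M$ over $\F_p$ are unbounded \cite{JM}.
\item If the Betti numbers of $\LL M$ over some field are unbounded, then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics \cite{GM}. For arbitrary coefficient fields see also \cite{MZ,JM}.
\item Fix a field $\Bbbk$ and a bumpy metric. There are constants $a,a'>0$ such that, for large $L$, the number $\mathcal N(L)$ of geometrically distinct closed geodesics of length at most $L$ satisfies $\mathcal N(L)\geq a\max_{i\leq a'L}\dim\h_i(\LL M;\Bbbk)$. This is the refinement by Ballmann and Ziller \cite{BZ} of a theorem of Gromov \cite{Gr}.
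\end{enumerate}
The proof of (2) in \cite{JM} runs as follows. By \cite{FHT1}, the algebra $\h_\ast(\Omega M;\F_p)$ is a finite module over a central polynomial subalgebra. By \cite{Mc}, this subalgebra has at least two generators. Suitable powers of them survive in the multiplicative spectral sequence of string homology.
\end{fact}

\begin{theorem}\label{te:unbounded}
Let $\Bbbk$ be any field. If the algebra $\h^\ast(M;\Bbbk)$ is not generated by one element, then the sequence $\dim\h_n(\LL M;\Bbbk)$ is unbounded.
\end{theorem}

\begin{proof}
We may assume that $\Bbbk$ is a prime field and, by \S\ref{fa:known}(1), that $\Bbbk=\F_p$. If $\h_\ast(\Omega M;\F_p)$ grows polynomially, then we apply \S\ref{fa:known}(2). Otherwise we apply Theorem \ref{te:free}.
\end{proof}

\begin{corollary}\label{co:geodesics}
Every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics in each of the following cases:
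\begin{enumerate}
\item The cohomology algebra of $M$ over some field is not generated by one element.
\item The integral homology of $M$ has torsion.
\item The dimension of $M$ is odd, and $M$ is not a homotopy sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
The first case follows from Theorem \ref{te:unbounded} and \S\ref{fa:known}(3). If the homology has $p$-torsion, then $\h^\ast(M;\F_p)$ is nonzero in two consecutive degrees. This is impossible for an algebra generated by one element of degree at least $2$, so (2) implies (1).

Finally, suppose that the dimension is odd and that (1) fails. The generator of $\h^\ast(M;\Q)$ has odd degree, so its square is zero and $M$ is a rational homology sphere. Since (2) fails too, $M$ is a simply connected integral homology sphere, hence a homotopy sphere. Thus (3) implies (1).
\end{proof}

\begin{corollary}
Let $M$ be endowed with a bumpy metric. If $M$ is rationally hyperbolic, then
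\[
 \liminf_{L\to\infty}\frac{\log\mathcal N(L)}{L}>0.
\]
If the homology of $\Omega M$ over some field does not grow polynomially, then the upper limit of this quotient is positive.
\end{corollary}

\begin{proof}
We combine \S\ref{fa:known}(4) with Theorem \ref{te:rational} and with Theorem \ref{te:free}, respectively.
\end{proof}

\end{document}
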